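\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{\textbf{The leading edge of a long bubble rising in a channel or in a tube}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent A long bubble rises steadily through an ideal liquid that fills a vertical channel or a circular tube. Garabedian argued in 1957 that the equations do not fix its speed. Computations by Vanden-Broeck, and by Doak and Vanden-Broeck for the tube, then suggested a precise picture: there is one bubble for each Froude number, and its apex is round below a critical value, pointed at this value, and cusped above it.

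\noindent We prove that this picture is correct in both geometries. In particular, the pointed bubble exists and has exactly one speed. In the channel we also prove that the round and pointed bubbles are convex, and we give explicit bounds for the critical Froude number.
\end{abstract}

\section{Introduction}

\subsection{Model and question}
Let $\Sigma=\R\times(0,1)$, with points $X=(x,y)$. The variable $x$ increases downwards, the line $\{y=0\}$ is the axis of symmetry, and $\{y=1\}$ is the wall. Take $k=0$ for a channel, $k=1$ for a tube, and set
$$
n=k+1,\qquad Lu=\dv(y^{-k}\nabla u),\qquad \vv=y^{-k}(u_y,-u_x),\qquad q=|\vv|.
$$
Given $\lambda>0$, the unknowns are a stream function $u\in C(\overline\Sigma)$ and a profile $h\in C([0,1))\cap C^1((0,1))$, with $h(y)\to+\infty$ as $y\to1$. The liquid occupies $\Omega=\{X\in\Sigma:\ x<h(y)\}$, the free boundary is $\Gamma=\Sigma\cap\partial\Omega$, and
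\begin{equation}\label{P}
\left\{
\begin{array}{ll}
Lu=0,\quad 0<u<1&\text{in }\Omega,\\
u=0&\text{in }\Sigma\setminus\Omega,\\
q^2=\lambda x&\text{on }\Gamma,\\
u(x,0)=0,\quad u(x,1)=1&\text{for }x\in\R,\\
\vv\to ne_1&\text{uniformly as }x\to-\infty.
\end{array}\right.
\end{equation}
We require that $u\in C^1(\Omega\cup\Gamma)$ and that $q$ be bounded on bounded sets. We also require that the film along the wall end up in free fall, in the weak sense
\begin{equation}\label{fall}
\lim_{N\to\infty}\frac1N\int_N^{2N}\mathcal E(x)\,dx=0,\qquad
\mathcal E(x)=\int_{\{h(y)>x\}}\bigl|\vv-\sqrt{\lambda x}\,e_1\bigr|^2y^k\,dy.
\end{equation}
This holds as soon as $\vv-\sqrt{\lambda x}\,e_1$ stays bounded in the film. Such a pair $(u,h)$ is called a \emph{bubble}, and $(h(0),0)$ is its \emph{apex}.

The origin of $x$ is the level at which Bernoulli's law gives zero speed on the surface. Thus $h\geq0$, and $h(0)$ is one of the unknowns. If the bubble rises with speed $V$ in a channel of width $\ell$, or in a tube of diameter $\ell$, then
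$$
\lambda=\frac{n^2}{F^2},\qquad\text{where }F=\frac V{\sqrt{g\ell}}\text{ is the Froude number.}
$$
For which $F$ is there a bubble, and how does $\Gamma$ meet the axis?

\subsection{Motivation}
The problem in the tube goes back to Dumitrescu \cite{Du} and to Davies and Taylor \cite{DT}. The problem in the channel, which describes a late stage of the Rayleigh--Taylor instability, was studied by Birkhoff and Carter \cite{BC}. These authors computed approximations to one bubble with a round apex. Garabedian \cite{G1} argued that there is in fact a whole interval of admissible speeds. Later he described a local solution with a conical apex \cite{G2}.

Vanden-Broeck \cite{V1,V2} found numerically one plane bubble for every $F$. The apex is round for $F<F_c\approx0.36$, has a corner of $120^\circ$ for $F=F_c$, and has a cusp for $F>F_c$. Doak and Vanden-Broeck \cite{DV} found the same three regimes in the tube. This picture is the starting point of the studies of speed selection by surface tension. To our knowledge, it has not been proved in either geometry.

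Two rigorous theories come close to it. The first is the variational theory of jets of Alt, Caffarelli and Friedman \cite{ACF1,ACF2,Fr}. Half of a plane bubble, reflected in the wall, is a jet falling from a straight nozzle, and our construction of solutions follows their method. The second is the local analysis of stagnation points by V\u{a}rv\u{a}ruc\u{a} and Weiss \cite{VW1,VW2}; see \cite{DPY,DYZ} for recent developments. It identifies Garabedian's cone as the only nontrivial scale invariant profile at a stagnation point on the axis. It does not say whether a flow in a tube realises this profile, nor for which speeds.

\subsection{Results}
We begin with existence and uniqueness.

\begin{thm}\label{t1}
Let $k\in\{0,1\}$. For every $F>0$ there is exactly one bubble. Its profile is positive and analytic on $(0,1)$. For $(x,y)\in\Sigma$, the numbers $u(x,y)$ and $h(y)$ are continuous nondecreasing functions of $F$.
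\end{thm}

\noindent{\bf Remark 1.} {\it Uniqueness is asserted in the class of Section 1.1, that is, among symmetric bubbles bounded by a graph. For $k=0$ this theorem is close to the results of \cite{ACF1}. The main point of the paper is the next one.}

\medskip
Let $P_{3/2}$ be the Legendre function, and set
$$
g_0(\vartheta)=\frac{\sin(3\vartheta/2)}{\sin\vartheta},\qquad g_1(\vartheta)=P_{3/2}'(\cos\vartheta).
$$
Let $\pi-\alpha_k$ be the first zero of $g_k$ in $(0,\pi)$. Thus $\alpha_0=60^\circ$, and $\alpha_1\approx65.2^\circ$ is the half opening of Garabedian's cone.

\begin{thm}\label{t2}
Let $k\in\{0,1\}$. There is $F_c\in(0,+\infty)$, depending only on $k$, such that the following holds as $y\to0$.
\begin{itemize}
\item[(i)] If $F<F_c$ the apex is round: $h(0)=0$, and $h(y)/y^2$ has a finite positive limit.
\item[(ii)] If $F=F_c$ the apex is pointed: $h(0)=0$, and $h(y)/y\to\cot\alpha_k$.
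\item[(iii)] If $F>F_c$ the apex is a cusp: $h(0)>0$, and $(h(y)-h(0))/y\to+\infty$.
\end{itemize}
\end{thm}

In the channel we also obtain global information.

\begin{thm}\label{t3}
Let $k=0$. If $F\leq F_c$, then $h$ is strictly convex. Moreover
$$
\frac{F_*}{\sqrt2}<F_c<F_*,\qquad\text{where}\quad
F_*^2=\frac32\exp\int_0^{\infty}\frac{\log t}{\sqrt{e^{\pi t}-1}}\,dt.
$$
\end{thm}

\noindent{\bf Remark 2.} {\it Numerically $F_*\approx0.45$, in agreement with the computed value of $F_c$. We do not prove convexity in the tube, and we do not address the selection of one speed by surface tension.}

\subsection{Discussion, organisation of the paper}
The approach resembles that of Caffarelli and Roquejoffre \cite{CR}. For a model of biological invasions, they ask how a one phase free boundary lands on a line, when the solution is monotone in the direction of that line. They rescale at the contact point and let the free boundary condition single out the limit. The outcome is a wedge when the natural scaling survives, and a parabola when it breaks down.

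Here both outcomes occur in a single family, together with a third one. They are told apart by a scale invariant number $\mu(r)$, which compares the speed on the axis, at height $r$ above the level $x=0$, with the speed of a free fall from height $r$. If $\mu$ is small at one scale, the contact is parabolic. If it is large at one scale, the liquid pushes the apex below $x=0$ and a cusp forms. Both conditions are open in $F$. Hence some $F$ satisfies neither, and for this $F$ the blow-up is a cone.

Theorem \ref{t3} uses the argument behind the two-dimensional rigidity theorem of \cite{CR}. There, $u_y+iu_x$ is an open map, so the furthest point of its image along a ray cannot come from the interior. We apply this to the logarithm of the quotient of the complex gradients of a bubble and of its dilate. Bernoulli's law then shows that the furthest point cannot come from the free boundary either.

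Section 2 proves Theorem \ref{t1}, Section 3 proves Theorem \ref{t2}, and Section 4 proves Theorem \ref{t3}. We write $x_\pm=\max(\pm x,0)$. The letter $C$ denotes universal constants, and $C'$ denotes constants that may depend on the bubble.

\section{The steady bubble}
The function $(1+2y-y^2)\cosh x$ is a positive supersolution of $L$. Hence the maximum principle holds for bounded subsolutions in every open subset of $\Sigma$. Applied to $u(x+t,y)-u(x,y)$ in $\Omega-te_1$, $t>0$, it shows that every bubble has $u_x\leq0$.

\subsection{Comparison}
The next proof is a Kato type inequality for the flux of vertical momentum. It needs no information on the shape of the apex.

\begin{prop}\label{comp}
Let $(u_j,h_j)$, $j=1,2$, be bubbles with parameters $\lambda_1\leq\lambda_2$. Then $h_2\leq h_1$ and $u_2\leq u_1$.
\end{prop}

\begin{proof}
Let $T_j=y^{-k}\bigl(|\nabla u_j|^2e_1-2\,\partial_xu_j\nabla u_j\bigr)$ in $\Omega_j$, and $T_j=0$ elsewhere. This field is divergence free in $\Omega_j$. If $\nu$ is the outer normal on $\Gamma_j$, then $T_j\cdot\nu=-q_j^2y^k\nu_1$. So, in the sense of distributions in $\Sigma$,
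$$
\dv T_j=\lambda_jh_j(y)\,y^k\,\delta_{x=h_j(y)}.
$$
Set $W=u_2-u_1$. Expanding the products gives, almost everywhere,
$$
(T_2-T_1)\cdot\nabla W=-y^{-k}|\nabla W|^2\,\partial_x(u_1+u_2)\geq0.
$$
Let $H_\e(t)=\min(t_+/\e,1)$, and integrate $\dv\bigl(H_\e(W)(T_2-T_1)\bigr)$ over $\Sigma\cap\{x<N\}$. The fields $T_j$ are bounded there. The factor $H_\e(W)$ vanishes on $\Gamma_2$, on the axis, on the wall, and at $x=-\infty$. For almost every $N$ we obtain
\begin{multline*}
\int_{\{x<N\}}H_\e'(W)\,(T_2-T_1)\cdot\nabla W\\
=\int_{\{h_1<N\}}H_\e\bigl(W(h_1(y),y)\bigr)\lambda_1h_1y^k\,dy+\int_{\{x=N\}}H_\e(W)(T_2-T_1)\cdot e_1\,dy.
\end{multline*}
Let $I=\{y\in(0,1):h_1(y)<h_2(y)\}$. Suppose $y\in I$ and $h_2(y)<N$. For $h_1(y)<x<h_2(y)$ the integrand on the left is $H_\e'(u_2)|\partial_xu_2|\,q_2^2y^k$, and its integral in $x$ tends to $\lambda_2h_2(y)y^k$ as $\e\to0$. Fatou's lemma yields
\begin{equation}\label{kato}
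\int_{I\cap\{h_2<N\}}\lambda_2h_2y^k\,dy\leq\int_{I\cap\{h_1<N\}}\lambda_1h_1y^k\,dy+\int_{D}(T_2-T_1)\cdot e_1\,dy,
\end{equation}
where $D=\{x=N,\ W>0\}\subset\Omega_2$.

Write $\vv_j=(a_j,b_j)$, so that $T_j\cdot e_1=(a_j^2-b_j^2)y^k$. Let $c=\sqrt{\lambda_2N}$. Since $\int_D(a_2-a_1)y^k\,dy=\int_DW_y\,dy=0$, the last term of \eqref{kato} equals
$$
\int_D\bigl((a_2-c)^2-(a_1-c)^2-b_2^2+b_1^2\bigr)y^k\,dy\leq\mathcal E_1(N)+\mathcal E_2(N)-c^2\int_{\{h_1<N<h_2\}}y^k\,dy.
$$
Consequently, for almost every $N$,
$$
\int_{I\cap\{h_1<N\}}\bigl(\lambda_2\min(h_2,N)-\lambda_1h_1\bigr)y^k\,dy\leq\mathcal E_1(N)+\mathcal E_2(N).
$$
The integrand is positive, and the left side is nondecreasing in $N$. By \eqref{fall}, the open set $I$ is empty. The maximum principle in $\Omega_2$ then gives $u_2\leq u_1$.
\end{proof}

\subsection{Construction by minimisation}
Write $\chi=\mathbf 1_{\{u>0\}}$ and consider the functional
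$$
J(u)=\int\bigl(y^{-k}|\nabla u|^2+\lambda x_+\,y^k\chi\bigr).
$$
We use the following classical facts on its bounded nonnegative local minimisers in $\Sigma$; see \cite{AC}, and \cite{ACF1,ACF2}, \cite[Chapter 3]{Fr} for the operator $L$. In them, $B_{2r}(X)\subset\Sigma$ and $r\leq y/4$.
\begin{itemize}
\item[(M1)] The function $u$ is locally Lipschitz, $Lu\geq0$, and $Lu=0$ in $\{u>0\}$. If $u(X)=0$, then $\sup_{B_r(X)}u\leq Cy^kr\sup_{B_{2r}(X)}\sqrt{\lambda x_+}$.
\item[(M2)] If $X\in\overline{\{u>0\}}$, then $\sup_{B_r(X)}u\geq C^{-1}y^kr\inf_{B_r(X)}\sqrt{\lambda x_+}$.
\item[(M3)] In $\Sigma\cap\{x>0\}$ the free boundary is locally an analytic curve, with $\{u>0\}$ on one side. The function $u$ is analytic up to it, and $q^2=\lambda x$ on it.
\item[(M4)] A locally uniform limit of local minimisers with parameters $\lambda_j\to\lambda$ is a local minimiser with parameter $\lambda$.
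\end{itemize}

Call $u$ \emph{admissible} if it is $H^1$ on bounded subsets of $\Sigma$, $0\leq u\leq y^n$, and $u(x,1)=1$. An admissible local minimiser solves $Lu=0$ in $\{x<0\}$, so it is positive there. It is also positive at the points $X_0=(0,y_0)$ of $\Sigma$. Otherwise (M1) would give $u=O(|X-X_0|^{3/2})$, against the Hopf lemma. So (M3) applies to the whole free boundary.

Since $J$ is infinite on $\Sigma$, we renormalise it. Let $c(x)=\max(n,\sqrt{\lambda x_+})$ and
$$
E(u)=\int_\Sigma\Bigl(|\vv-ce_1|^2\chi+(c^2-\lambda x_+)(1-\chi)\Bigr)y^k.
$$
The integrand is nonnegative. Because $\int_0^1u_y\,dy=1$, its integral in $y$ differs from that of the integrand of $J$ by $(c^2-\lambda x_+)/n-2c$, which does not depend on $u$. A \emph{monotone minimiser} is an admissible local minimiser of $J$ that is continuous in $\overline\Sigma$, nonincreasing in $x$, and has $E(u)<\infty$.

\begin{lm}\label{exist}
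There is a monotone minimiser. It can be chosen with $E(u)$ bounded locally uniformly in $\lambda>0$.
\end{lm}

\begin{proof}
The function $u_0=\bigl(1-c(x)(1-y^n)/n\bigr)_+$ is admissible. The first component of its velocity is $c$ where it is positive, so $E(u_0)=\int y^{-k}(\partial_xu_0)^2$. The integral in $y$ vanishes for $x<n^2/\lambda$, has at worst a logarithmic singularity at $x=n^2/\lambda$, and is $O(x^{-5/2})$ at infinity. Hence $E(u_0)$ is finite, and locally bounded in $\lambda$.

On each set $\{|x|<N\}$, the functional $E$ differs from $J$ by a constant, so it is coercive and weakly lower semicontinuous. Therefore $E$ has a minimiser $u$ among admissible functions. Truncating a competitor at $0$ and at $y^n$ does not increase the integral in $y$ of the integrand of $J$. So $u$ is a local minimiser of $J$. It is continuous at the axis because $u\leq y^n$. It is continuous at the wall by the usual comparison with solutions of $Lu=0$ in half discs and Morrey's lemma.

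For $t>0$, the function $u^t=u(\cdot+te_1)$ minimises the translated functional $E^t$. Computing on each section, we find
$$
E(\max(u,u^t))+E^t(\min(u,u^t))+\lambda\int_{\{u^t>0=u\}}\bigl((x+t)_+-x_+\bigr)y^k=E(u)+E^t(u^t).
$$
Hence $\{u^t>0=u\}$ has measure zero, and it is empty by (M3). The maximum principle in $\{u^t>0\}$ gives $u^t\leq u$.
\end{proof}

Let $u$ be any monotone minimiser. Define $h$ by $\{u>0\}\cap\Sigma=\{x<h(y)\}$, and set
$$
U=u/y^n\in[0,1].
$$
We have $Lu=y\,\bigl(U_{xx}+U_{yy}+\frac{k+2}yU_y\bigr)$. We therefore regard $U$ as a function of $(x,Y)\in\R\times\R^{k+3}$, with $y=|Y|<1$. The axis is removable. So $U$ is subharmonic, and it is harmonic in the half cylinder $\{x<0\}$.

\begin{lm}\label{almost}
The function $h$ is finite, positive and analytic on $(0,1)$. The pair $(u,h)$ has all the properties of a bubble, except possibly the existence of a finite limit of $h$ at $0$.
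\end{lm}

\begin{proof}
Condition \eqref{fall} follows from $E(u)<\infty$. Let $A(x)=\int_0^1\chi y^k\,dy$, a nonincreasing function. For large $x$, the Cauchy--Schwarz inequality gives $(1-cA)^2\leq\mathcal E$. Hence $A(x)\to0$. As $u$ is a bounded subsolution, $u(x,\cdot)\to0$ locally uniformly in $(0,1)$ as $x\to+\infty$. By (M2), $h$ is locally bounded on $(0,1)$. Continuity at the wall gives $h(y)\to+\infty$ as $y\to1$.

Suppose that $u_x=0$ at a free boundary point. The tangent there is $e_1$, and differentiating $q^2=\lambda x$ along it gives $2y^{-2k}u_yu_{xy}=\lambda$. So $u_x$ increases in the direction of the inner normal, contrary to $u_x\leq0$. Thus $u_x<0$ on the free boundary, and $h$ is analytic.

In $\{x<0\}$ the function $U$ is bounded, harmonic, and equal to $1$ on the wall. Hence $U\to1$ and $\nabla U\to0$ as $x\to-\infty$, which gives $\vv\to ne_1$. Finally, for $y\leq1/2$ we have
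\begin{equation}\label{grad}
q(X)\leq C\sup_{B_{y/2}(X)}U+C\sqrt{\lambda(x_++y)}.
\end{equation}
This is the interior gradient estimate if $u>0$ in $B_{y/16}(X)$. Otherwise we combine that estimate with (M1) at the nearest zero of $u$. So $q$ is bounded on bounded sets.
\end{proof}

\subsection{Basic bounds near the axis}
For $0<r\leq1/8$ set
$$
m(r)=U(-r,0),\qquad \mu(r)=\frac{m(r)^2}{\lambda r}.
$$
The function $m$ is nondecreasing. The Harnack inequality in $\{x<0\}$ and the monotonicity in $x$ give, for $y\leq4r$,
\begin{equation}\label{harnack}
U(x,y)\leq Cm(r)\ \text{ if }x\geq-4r,\qquad U(x,y)\geq m(r)/C\ \text{ if }x\leq-r/4.
\end{equation}

The free boundary condition bounds the position of $\Gamma$ in terms of the speed. To use it, fix $y_0\leq1/2$ and $\rho\leq y_0/4$, and let
$$
\xi^+=\max_{|y-y_0|\leq\rho}\Bigl(h(y)+\sqrt{\rho^2-(y-y_0)^2}\Bigr),\quad
\xi^-=\min_{|y-y_0|\leq\rho}\Bigl(h(y)-\sqrt{\rho^2-(y-y_0)^2}\Bigr).
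$$
The disc $B_\rho(\xi^+,y_0)$ lies in $\{u=0\}$ and touches $\Gamma$ at a point $P^+$, whose abscissa is at least $\xi^+-\rho\geq h(y_0)$. The disc $B_\rho(\xi^-,y_0)$ lies in $\Omega$ and touches $\Gamma$ at a point $P^-$, whose abscissa is at most $\xi^-+\rho\leq h(y_0)$. Therefore
\begin{equation}\label{discs}
q(P^-)^2\leq\lambda h(y_0)\leq q(P^+)^2.
\end{equation}
Take $\rho=y_0/4$, and bound $q(P^+)$ with the usual barrier in the annulus of radii $\rho$ and $2\rho$. We get
\begin{equation}\label{up}
\sqrt{\lambda h(y_0)}\leq C\sup\{U(x,y):\ x\geq h(y_0)-y_0,\ y\leq2y_0\}.
\end{equation}
In particular, by \eqref{harnack},
\begin{equation}\label{hmu}
h(y)\leq C\mu(r)\,r\qquad\text{for }0<y\leq2r.
\end{equation}

\begin{lm}\label{tip}
The function $h$ has a finite limit $h(0)$ at $0$. If $h(0)>0$, then $(h(y)-h(0))/y\to+\infty$ as $y\to0$.
\end{lm}

\begin{proof}
We first claim that, if $h(y_j)\leq x_*+Ky_j$ for some $K>0$ and some sequence $y_j\to0$, then $U\to0$ at $(x_*,0)$. Let $S(r)$ be the supremum of $U$ in the ball of $\R^{k+4}$ with centre $(x_*,0)$ and radius $r$. The function $U$ vanishes on the piece of cylinder
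$$
\{|Y|=y_j,\ Ky_j\leq x-x_*\leq(K+1)y_j\},
$$
which is a dilate of a fixed set of positive capacity. Hence $S(y_j)\leq(1-\gamma)S((K+3)y_j)$, where $\gamma>0$ does not depend on $j$. So $S(0^+)=0$, as claimed.

By \eqref{hmu}, $h$ is bounded near $0$. Suppose that $\liminf h<x_*<\limsup h$. By the claim and the monotonicity in $x$, $U\to0$ as $y\to0$, uniformly in $x\geq x_*$. Then \eqref{up} gives $\limsup h=0$, which is absurd. So $h(0)$ exists. If $(h(y)-h(0))/y$ is bounded above along a sequence tending to $0$, then $U\to0$ at the apex, and \eqref{up} gives $h(0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
By Lemmas \ref{almost} and \ref{tip}, every monotone minimiser is a bubble. Lemma \ref{exist} gives existence, and Proposition \ref{comp} gives uniqueness and monotonicity. Call the bubble $(u_\lambda,h_\lambda)$.

Let $\lambda_j\to\lambda$. By (M1) and the bounds $u_{\lambda+1}\leq u_{\lambda_j}\leq y^n$, valid for large $j$, a subsequence of $(u_{\lambda_j})$ converges locally uniformly in $\overline\Sigma$. By (M4) and lower semicontinuity, the limit is a monotone minimiser. So it is $u_\lambda$. This implies $\liminf h_{\lambda_j}\geq h_\lambda$ on $(0,1)$, and (M2) implies $\limsup h_{\lambda_j}\leq h_\lambda$.
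\end{proof}

\section{The free boundary near the apex}
We first show that the free boundary condition passes to a blow-up limit, whether or not the blow-up respects the natural scaling $\sigma=1/2$.

\begin{lm}\label{sharp}
Let $\sigma>0$, $\kappa\geq0$ and $r_j\to0$. Assume that, locally uniformly for $y>0$,
$$
h(r_jy)/r_j\to\kappa y,\qquad v_j(X):=r_j^{-n-\sigma}u(r_jX)\to v(X),
$$
and that $v>0$ in $\{x<\kappa y\}$. Then $\lambda h(r_j)/r_j^{2\sigma}\to|\nabla v(\kappa,1)|^2$, the gradient being taken from the positive side.
\end{lm}

\begin{proof}
The function $v$ solves $Lv=0$ in $\{x<\kappa y\}$ and vanishes elsewhere. It is smooth up to the ray $\{x=\kappa y,\ y>0\}$, where its gradient is not zero. Apply \eqref{discs} with $y_0=r_j$ and $\rho=\delta r_j$, where $\delta$ is small and fixed. Along a subsequence, $Q_j^\pm=P^\pm/r_j$ tends to a point $Q^\pm$ of the ray with $|y-1|\leq\delta$. Since $y^{-k}|\nabla v_j|=q/r_j^\sigma$, it suffices to prove
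\begin{equation}\label{stab}
\limsup|\nabla v_j(Q_j^+)|\leq|\nabla v(Q^+)|,\qquad\liminf|\nabla v_j(Q_j^-)|\geq|\nabla v(Q^-)|,
\end{equation}
and then to let $\delta\to0$.

If $t_j\to0$ slowly enough, then $\tilde v_j(X)=v_j(Q_j^\pm+t_jX)/t_j$ converges uniformly in $B_1$ to $(\nabla v(Q^\pm)\cdot X)_+$. The rescaled operators $y^kL$ tend to the Laplacian. The rescaled touching discs $D_j$ tend to a half plane. In the case $+$ the limit function vanishes in this half plane, and in the case $-$ it is harmonic there. In both cases the half plane is therefore bounded by $\{\nabla v(Q^\pm)\cdot X=0\}$.

Let $Z_j$ solve the rescaled equation in $B_1\setminus\overline{D_j}$ in the case $+$, and in $B_1\cap D_j$ in the case $-$, with data $0$ on $\partial D_j$ and $\tilde v_j$ on $\partial B_1$. Then $\tilde v_j\leq Z_j$ in the first case, and $\tilde v_j\geq Z_j$ in the second. By the boundary Schauder estimates, $\nabla Z_j(0)\to\nabla v(Q^\pm)$. This proves \eqref{stab}.
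\end{proof}

\subsection{Two ways in which the scaling breaks down}

\begin{prop}\label{round}
There is a universal $\e_0>0$ such that, if $\mu(r_0)<\e_0$ for some $r_0\leq1/8$, then for some $a>0$
$$
U=ax_-+o(|X|)\ \text{ as }X\to0,\qquad \lambda h(y)=a^2y^2+o(y^2)\ \text{ as }y\to0.
$$
\end{prop}

\begin{proof}
Suppose that $\mu(r)<\e_0$. Let $\delta=C\mu(r)r$ be the bound in \eqref{hmu}; for small $\e_0$ we have $\delta\leq r/2$. Consider the half ball of $\R^{k+4}$ with centre $(\delta,0)$ and radius $2r$ that lies in $\{x<\delta\}$. There, $U$ is subharmonic, is at most $Cm(r)$, and vanishes on the flat side. So $U(-\e_0r,0)\leq Cm(r)(\delta+\e_0r)/r$, and
$$
\mu(\e_0r)\leq C\,\frac{(\e_0+\mu(r))^2}{\e_0}\,\mu(r)\leq4C\e_0\,\mu(r).
$$
Fix $\e_0$ with $4C\e_0\leq1/2$. By iteration and the monotonicity of $m$, we get $\mu(r)\leq C'r^\beta$ for some $\beta\in(0,1)$. By \eqref{hmu}, $0\leq h(y)\leq C'y^{1+\beta}$ for small $y$.

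The boundary Lipschitz estimate in the $C^{1,\beta}$ domain $\{x<C'|Y|^{1+\beta}\}$ now gives $U(x,y)\leq C'y^{1+\beta}$ for $x\geq0$. In $\{x<0\}$, the function $U$ is thus positive and harmonic, with boundary data $O(|Y|^{1+\beta})$. The Poisson formula yields $U=a|x|+o(|X|)$ there, and $a>0$ by the Hopf lemma. Finally, apply Lemma \ref{sharp} with $\sigma=1$, $\kappa=0$ and $v=ax_-y^n$. It gives $\lambda h(r)/r^2\to a^2$.
\end{proof}

\begin{prop}\label{cusp}
There is a universal $K_0$ such that, if $\mu(r)>K_0$ for some $r\leq1/8$, then $h(0)\geq r$.
\end{prop}

\begin{proof}
Consider the interior disc of \eqref{discs}, with $y_0=r$ and $\rho=r/4$. We have $\xi^-\geq-r/4$, and the discs $B_\rho(x,r)$, $x\leq\xi^-$, lie in $\Omega$. By \eqref{harnack} and a Harnack chain,
$$
U(x,r)\geq m(r)/C\qquad\text{for }x\leq\min(\xi^-,7r).
$$
If $\xi^-\leq7r$, the Hopf lemma gives $m(r)/C\leq q(P^-)\leq\sqrt{8\lambda r}$. This is impossible for large $K_0$, so $\xi^->7r$.

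Set $v(X)=u(rX)/(r^nm(r))$ in the box $R=[-1,7]\times[0,1]$. There is a universal $\gamma>0$ such that $v\geq2\gamma y^n$ on the sides $\{x=-1\}$ and $\{y=1\}$. On the free boundary of $v$ in $R$ we have $y^{-2k}|\nabla v|^2=x/\mu(r)\leq7/K_0$. We take $K_0>7/\gamma^2$.

We compare $v$ with the cusped barrier
$$
b(x,y)=y^n+y^{n+1/2}-(x_+/5)^4.
$$
For $0<y\leq1$ we have $b\leq2y^n$ and $y^{-k}|\nabla b|\geq1$, and $b<0$ when $x\geq6$. Where $b\geq0$ we have $(x_+/5)^2\leq\sqrt2\,y^{n/2}$, so that
$$
y^kLb=\frac12\Bigl(n+\frac12\Bigr)y^{n-3/2}-\frac{12}{25}\Bigl(\frac{x_+}5\Bigr)^2\geq\Bigl(\frac34-\frac{12\sqrt2}{25}\Bigr)y^{n/2}>0.
$$
For $\delta>0$ and $-7\leq t\leq1$, let $b_t=\gamma\,(b(x-t,y)-\delta)$. We claim that $v>b_t$ on $R\cap\{b_t\geq0\}$. This set is empty for $t=-7$. If the claim fails for a first $t$, then $v\geq b_t$ in $R$, with equality at a point where $b_t\geq0$. This point is not on $\partial R$, by the bounds above. It is not in $\{v>0\}$, because $Lb_t>0$. It is not on the free boundary, because there we would have $\gamma^2\leq7/K_0$. The claim follows.

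Take $t=1$ and let $\delta\to0$. We obtain $v\geq\gamma y^n$ in $R\cap\{x\leq1\}$, hence $h>r$ on $(0,r)$.
\end{proof}

\subsection{Rigidity when the scaling survives}

\begin{prop}\label{point}
Assume that $\e_0\leq\mu(r)\leq K_0$ for all $r\leq1/8$. Then $h(y)/y\to\cot\alpha_k$ as $y\to0$, and $\mu(r)\to\mu_*$ as $r\to0$, where $\mu_*>0$ depends only on $k$.
\end{prop}

\begin{proof}
By \eqref{grad}, \eqref{harnack} and \eqref{hmu}, we have $h(y)\leq Cy$ and $U+q\leq C\sqrt{\lambda|X|}$ near the origin. Let $d=n+1/2$. We use the monotonicity formula of \cite{VW1,VW2}, for the quantity
$$
M(r)=\frac1{r^{k+3}}\int_{\Omega\cap B_r}\bigl(y^{-k}|\nabla u|^2+\lambda xy^k\bigr)-\frac d{r^{k+4}}\int_{\Omega\cap\partial B_r}y^{-k}u^2.
$$
Its proof is short in our setting. The field
$$
y^{-k}\bigl(|\nabla u|^2X-2(X\cdot\nabla u)\nabla u\bigr)+\lambda xy^kX
$$
has divergence $(k+3)\lambda xy^k-ky^{-k}|\nabla u|^2$ in $\Omega$. The field $y^{-k}u\nabla u$ has divergence $y^{-k}|\nabla u|^2$. Neither has any flux through $\Gamma$ or through the axis. Integrating both over $\Omega\cap B_r$, we find
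$$
M'(r)=\frac2{r^{k+5}}\int_{\Omega\cap\partial B_r}y^{-k}(X\cdot\nabla u-du)^2.
$$
As $M$ is bounded near $0$, it has a finite limit there.

Let $r_j\to0$. A subsequence of $v_j=r_j^{-d}u(r_j\,\cdot)$ converges locally uniformly to a function $v$, which solves $Lv=0$ where it is positive. Since $M(Rr_j)-M(r_j/R)\to0$ for every $R$, the function $v$ is homogeneous of degree $d$. It is nonincreasing in $x$ and vanishes for $x\geq Cy$. It is positive for $x<0$, because $\mu\geq\e_0$. So $\{v>0\}=\{x<\kappa y\}$ for some finite $\kappa\geq0$.

In this cone, $v/y^n$ is an axially symmetric harmonic function in $\R^{k+4}$, homogeneous of degree $1/2$. Let $\vartheta$ be the angle with the negative $x$ axis. Separation of variables gives
$$
v=AG\ \text{ in }\{x<\kappa y\},\qquad G=y^n|X|^{1/2}g_k(\vartheta),\qquad A>0.
$$
Hence $\kappa=\cot\alpha_k$. The positivity of $v$ in the cone, together with (M2) outside it, shows that $h(r_jy)/r_j\to\kappa y$ locally uniformly. Lemma \ref{sharp} with $\sigma=1/2$ gives $\lambda\kappa=A^2|\nabla G(\kappa,1)|^2$. Thus neither $\kappa$ nor $A^2/\lambda$ depends on the sequence or on $\lambda$. Finally $\mu(r_j)\to g_k(0)^2A^2/\lambda$.
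\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
By Theorem \ref{t1} and the harmonicity of $U$ in $\{x<0\}$, the number $m_\lambda(r)$ is continuous and nonincreasing in $\lambda$. We have $1/C\leq m_\lambda(1/8)\leq1$, the lower bound coming from $U=1$ on the wall. Consider
$$
\mathcal R=\{\lambda:\ \inf_r\mu_\lambda(r)<\e_0\},\qquad\mathcal C=\{\lambda:\ \sup_r\mu_\lambda(r)>K_0\}.
$$
These sets are open. The first contains all large $\lambda$, and the second contains all small $\lambda$. They are disjoint, since $h(0)=0$ on $\mathcal R$ by Proposition \ref{round}, and $h(0)>0$ on $\mathcal C$ by Proposition \ref{cusp}. By monotonicity,
$$
\mathcal C=(0,\lambda^-),\qquad\mathcal R=(\lambda^+,+\infty),\qquad0<\lambda^-\leq\lambda^+<+\infty.
$$
For $\lambda\in[\lambda^-,\lambda^+]$, Proposition \ref{point} gives $m_\lambda(r)^2/r\to\lambda\mu_*$. The left side is nonincreasing in $\lambda$, while the right side is strictly increasing. Hence $\lambda^-=\lambda^+$.

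Set $F_c=n/\sqrt{\lambda^+}$. Then (i) is Proposition \ref{round}, (ii) is Proposition \ref{point}, and (iii) follows from Proposition \ref{cusp} and Lemma \ref{tip}.
\end{proof}

\section{The channel: the complex gradient and convexity}
Let $k=0$. The function $f=u_y+iu_x$ is holomorphic in $\Omega$, and $\Im f<0$. Let $w=\varphi+i\psi$ be its primitive with $\psi=u$ and $w=0$ at the apex. As $u$ is the harmonic measure of the wall, $w$ maps $\Omega$ conformally onto the strip $\{0<\psi<1\}$, and it maps $\Gamma$ onto the positive real axis. We take $w$ as the variable and write
$$
\omega(w)=\log f=\log q-i\theta,\qquad0<\theta<\pi.
$$
The function $\omega$ is holomorphic up to the boundary of the strip, except at $0$. The angle $\theta$ vanishes on $\{\psi=1\}$ and on the negative real axis. On the positive real axis set $p(\varphi)=2q^3/(3\lambda)$. Since $dx/d\varphi=q^{-1}\cos\theta$ along $\Gamma$, the condition $q^2=\lambda x$ gives
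\begin{equation}\label{hod}
p'=\cos\theta,\qquad-\theta_\psi=\partial_\varphi\log q=\frac{\cos\theta}{3p}.
\end{equation}
Also $h'=\cot\theta$. So we must prove that $\theta$ is nonincreasing along $\Gamma$.

\subsection{A 2D rigidity result}
We first locate the boundary values of $\theta$.

\begin{lm}\label{limits}
Let $F<F_c$. Then $\theta\leq\pi/2$, and $\theta\to0$ uniformly as $\varphi\to\pm\infty$. As $w\to0$ we have $\theta=\frac12(\pi-\arg w)+o(1)$, and $p(\varphi)/\varphi^{3/2}$ has a finite positive limit as $\varphi\to0$.
\end{lm}

\begin{proof}
Reflect $(\theta-\pi/2)_+$ evenly across the positive real axis. By \eqref{hod}, we get a bounded subharmonic function in $\{|\psi|<1\}\setminus(-\infty,0]$. It vanishes on the boundary, except possibly at $0$, so it is zero.

As $\varphi\to+\infty$ we have $p\to+\infty$. Any limit of translates of $\theta$ is then a bounded harmonic function in the strip, with zero Dirichlet data on one side and zero Neumann data on the other. It vanishes, and the convergence holds up to the boundary. The limit at $-\infty$ is part of \eqref{P}.

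Near the apex, Proposition \ref{round} gives $q\sim ay$ on $\Gamma$. Since $d\varphi\geq q\,dy$, we deduce $p\leq C'\varphi^{3/2}$. For small $\varphi_0>0$, compare $v=\pi/2-\theta$ with the harmonic function
$$
Z=2\pi\Bigl(\frac{(\varphi-\varphi_0)^2-\psi^2}{\varphi_0^2}+\frac\psi{\varphi_0}\Bigr)
$$
in the upper half disc of centre $\varphi_0$ and radius $\varphi_0/2$. We have $Z\geq0$ there, and $Z\geq\pi/2$ on the half circle. A positive maximum of $v-Z$ is thus attained on the diameter, at a point where $\sin v/(3p)=v_\psi\leq2\pi/\varphi_0$. As $Z(\varphi_0)=0$, it follows that $v(\varphi_0)\leq C'\varphi_0^{1/2}$.

Hence the boundary values of the bounded harmonic function $\theta$ tend to $\pi/2$ on the right of $0$, and are $0$ on its left. This gives the behaviour of $\theta$ at $0$. It also gives $h'(y)\to0$, so that $\varphi\sim ay^2/2$ on $\Gamma$. The statement on $p$ follows.
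\end{proof}

Fix $s>1$, and define on the closed strip $\{0\leq\psi\leq1/s\}$, deprived of $0$,
$$
\Phi(w)=\omega(sw)-\omega(w).
$$

\begin{prop}\label{omit}
Let $F<F_c$. Then $\Phi$ takes no value in the quadrant
$$
\bigl\{\Re\zeta\geq\tfrac13\log s,\ \Im\zeta<0\bigr\}.
$$
\end{prop}

\begin{proof}
We have $\Im\Phi=\theta(w)-\theta(sw)$. This is zero on the negative real axis and positive on $\{\psi=1/s\}$. By Lemma \ref{limits}, it tends to $0$ at the origin and at infinity. So each set $\{\Im\Phi\leq-\e\}$, $\e>0$, is compact, and meets the boundary of the strip only on the positive real axis.

Suppose that $\Phi$ takes a value in the quadrant. By compactness, the image of $\Phi$ has a lowest point $\Phi(w_1)$ on the vertical line through this value. Since $\Phi$ is an open map, $w_1$ is not an interior point. Thus $w_1=\varphi>0$. At this point
$$
p(s\varphi)\geq s\,p(\varphi),\qquad\theta(\varphi)<\theta(s\varphi)\leq\frac\pi2.
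$$
By \eqref{hod},
$$
3\Re\Phi'(w_1)=\frac{s\cos\theta(s\varphi)}{p(s\varphi)}-\frac{\cos\theta(\varphi)}{p(\varphi)}\leq\frac{\cos\theta(s\varphi)-\cos\theta(\varphi)}{p(\varphi)}<0.
$$
So $\Phi$, which is holomorphic in a full neighbourhood of $w_1$, is invertible there. For small $t>0$ it takes the value $\Phi(w_1)-it$ at a point $w_1-it/\Phi'(w_1)+O(t^2)$. The imaginary part of this point is $-t\Re(1/\Phi'(w_1))+O(t^2)>0$, so the point lies inside the strip. This contradicts the choice of $w_1$.
\end{proof}

\subsection{Convexity and the critical Froude number}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $F<F_c$, $s>1$, and $P(\varphi)=p(s\varphi)-s\,p(\varphi)$. By Lemma \ref{limits}, $P>0$ for small $\varphi$. Wherever $P\geq0$, Proposition \ref{omit} gives $\theta(s\varphi)\leq\theta(\varphi)$, and therefore
$$
P'(\varphi)=s\bigl(\cos\theta(s\varphi)-\cos\theta(\varphi)\bigr)\geq0.
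$$
So $P$ stays positive, and $\theta(s\varphi)\leq\theta(\varphi)$ for all $\varphi>0$ and $s>1$. Thus $h$ is convex. By the continuity in Theorem \ref{t1}, it is also convex for $F=F_c$. It is analytic and not affine, hence strictly convex.

Now let $F=F_c$. By Theorem \ref{t2} and convexity, $p(0)=0$ and $0<\theta<\pi/3$ on $\Gamma$. Then \eqref{hod} gives
\begin{equation}\label{pb}
\varphi/2<p(\varphi)<\varphi.
\end{equation}
In the variable $\zeta=e^{\pi w}$, the function $\omega$ extends by reflection to $\mathbb C\setminus[1,+\infty)$. It vanishes at $\zeta=0$, and its imaginary part is bounded. So it lies in the Hardy space $H^2$, and $\Re\omega$ is the Poisson integral of its boundary values. The harmonic measure of the slit, seen from $0$, is
$$
\frac{d\zeta}{\pi\zeta\sqrt{\zeta-1}}=\frac{d\varphi}{\sqrt{e^{\pi\varphi}-1}}.
$$
Hence $\log q^3=\log(3\lambda p/2)$ has mean zero for this measure. As $\lambda=F_c^{-2}$,
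$$
F_c^2=\frac32\exp\int_0^\infty\frac{\log p(\varphi)}{\sqrt{e^{\pi\varphi}-1}}\,d\varphi,
$$
and the bounds follow from \eqref{pb}.
\end{proof}

\end{document}
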